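\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{example}[lemma]{Example}
\newtheorem{remark}[lemma]{Remark}

\def\Z{\mathbb{Z}}
\def\R{\mathbb{R}}
\def\PP{\mathbb{P}}
\def\EE{\mathbb{E}}

\begin{document}

\title[Persistence in ballistic annihilation]{Persistence and clustering in ballistic annihilation\\ with continuous velocities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider ballistic annihilation on the line with an arbitrary atomless velocity law. We show that a finite system splits into non-interacting blocks distributed as the cycles of a uniform random permutation, and that the survivors correspond to the odd cycles. This determines the joint law of the surviving velocities, gives a short proof of the theorem of Broutin and Marckert on their number, and yields an exact analogue of Sparre Andersen's formula for the survival probability of a particle. In the infinite system, the surviving velocities form a Poisson process. As applications, we prove polynomial decay of the particle density for symmetric laws with a bounded density, and we establish the conjectured phase transition in the bullet problem, with its critical speed, for an explicit class of continuous speed laws.
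\end{abstract}

\maketitle

\section{Introduction}

Place particles at points $0<x_1<x_2<\cdots$ and let the $i$th particle move with constant velocity $v_i$. When two particles meet, both are removed. This process is called \textit{ballistic annihilation}. Add a test particle of velocity $c$ at the origin, and let $\theta_n(c)$ be the probability that it is never hit when only the first $n$ particles are present. This \textit{survival probability} is the basic quantity behind the long-time behavior of the system.

In the classical case the velocities are $\pm1$. Collisions then pair the particles like parentheses, and survival is a persistence event for a random walk. For a walk $S_n$ with i.i.d.\ steps, Sparre Andersen's formula \cite{andersen,spitzer} reads
\begin{equation}\label{eq:SA}
\sum_{n\ge0}\PP(S_1>0,\dots,S_n>0)\,u^n=\exp\Big(\sum_{n\ge1}\PP(S_n>0)\frac{u^n}{n}\Big).
\end{equation}
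The encoding by a walk explains the $t^{-1/2}$ decay of the particle density \cite{elskens}. It also gives the clustering rates of excitable cellular automata whose domain walls have two velocities \cite{durrett,fisch}. Lyu and Sivakoff \cite{lyu} extended the persistence asymptotics to correlated steps, and so treated the 3-color firefly automaton.

With three or more velocities, the outcome depends on the order of the collisions, and the encoding by a walk is lost. The symmetric three-velocity model was solved by Haslegrave, Sidoravicius and Tournier \cite{HST}. Much less is known for continuous velocity laws. Physicists predict that the density decays as a nontrivial power, and that the remaining velocities concentrate at one value \cite{BRL,piasecki}. The best known mathematical form of the question is the \textit{bullet problem}. A gun fires one bullet per second with i.i.d.\ speeds, and colliding bullets annihilate. It is conjectured that, for uniform speeds, a first bullet that is fast enough but slower than the maximal speed survives with positive probability. Survival has been proved for certain laws with atoms \cite{dygert,ST}, and Meisel \cite{meisel} gave a pathwise description of the critical speed. For continuous laws, the main exact result is due to Broutin and Marckert \cite{BM}. By an intricate argument, they showed that the \textit{number} of survivors among $n$ bullets has a universal law, which is also that of the number of odd cycles in a random permutation.

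In this paper we show that the theory behind \eqref{eq:SA} extends to every atomless velocity law, although there is no underlying walk. The role of the average $S_n/n$ is played by a rotation speed of $n$ particles on a circle.

We now state the results. Put $x_0=0$. Throughout, the gaps $d_i=x_i-x_{i-1}>0$ are i.i.d., and the velocities are i.i.d.\ with an atomless law $\mu$, independent of the gaps. Repeat the first $n$ particles periodically, so that $x_{i+n}=x_i+x_n$ and $v_{i+n}=v_i$ for $i\in\Z$. This is the same as running $n$ particles on a circle. Let $T_i\in(0,\infty]$ be the lifetime of particle $i$ in this system, and define the \textit{rotation speed}
\begin{equation}\label{eq:Gamma}
\Gamma_n=\max_{0\le k<n}\ \inf_{i>k}\Big(v_i+\frac{x_i-x_k}{T_i}\Big).
\end{equation}
It is the largest velocity of a ray, issued from one of the starting points, that is never crossed from the right. We will see that for odd $n$ it is simply the velocity of the only survivor on the circle.

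Our key result is the following decomposition.

\begin{theorem}\label{thm:cycles}
Almost surely, the system of the first $n$ particles splits into consecutive blocks that do not interact. Each block has a slope, and the slopes increase from left to right. A block of even length has no survivor. A block of odd length has exactly one, whose velocity is the slope of the block. The collection of pairs (length, slope) has the same law as
\[
\{(\ell_1,\Gamma^{(1)}),\dots,(\ell_r,\Gamma^{(r)})\},
\]
where $\ell_1,\dots,\ell_r$ are the cycle lengths of a uniform permutation of $n$ elements and, given these, the $\Gamma^{(i)}$ are independent with $\Gamma^{(i)}\overset{d}{=}\Gamma_{\ell_i}$.
\end{theorem}

The blocks are defined in Section \ref{sec:proof}. They are the counterpart of the faces of the convex minorant of a random walk, whose cycle structure goes back to Sparre Andersen and Spitzer (see \cite{APRU}). Counting the odd blocks gives the theorem of \cite{BM}.

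Suppose now that the support of $\mu$ is bounded below. Then the infinite system on the half-line is well defined, since each bounded region of space-time depends on finitely many particles. Let $\theta(c)$ be the survival probability of the test particle in this system. It is non-increasing in $c$, and we define the \textit{critical velocity} $c_*=\sup\{c:\theta(c)>0\}$.

\begin{theorem}\label{thm:SA}
For all $c\in\R$ and $u\in[0,1)$,
\begin{equation}\label{eq:main}
\sum_{n\ge0}\theta_n(c)\,u^n=\exp\Big(\sum_{n\ge1}\PP(\Gamma_n>c)\frac{u^n}{n}\Big).
\end{equation}
If the support of $\mu$ is bounded below, then
\begin{equation}\label{eq:theta}
\theta(c)=\exp\Big(-\sum_{n\ge1}\frac{\PP(\Gamma_n\le c)}{n}\Big).
\end{equation}
In this case, the velocities of the particles that survive forever in the half-line system (without test particle) form a Poisson process on $(-\infty,c_*)$ with intensity $\sum_{n\text{ odd}}n^{-1}\PP(\Gamma_n\in\cdot\,)$.
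\end{theorem}

These results include the bullet problem. A bullet fired at time $x_i$ with speed $s_i$ passes distance $y$ at time $x_i+y/s_i$. Exchanging the roles of time and distance does not change the order of the crossings along any line, so it gives ballistic annihilation with $v_i=1/s_i$. In particular, for uniform speeds, the speeds of the surviving bullets form a Poisson process.

We give two applications. For both, take unit gaps and let $\mu$ be symmetric and supported in $[-1,1]$. Start one particle at each site of $\Z$, and let $\rho(t)$ be the probability that particle $0$ is alive at time $t$.

\begin{theorem}\label{thm:density}
There is an absolute constant $C$ such that, for all $t>0$ and $\ell\ge1$,
\begin{equation}\label{eq:travel}
\PP(\text{particle $0$ is alive at time $t$ and } |v_0|t\ge\ell)\le C\ell^{-1/4}.
\end{equation}
In particular, if $\mu$ has a bounded density, then $\rho(t)=O(t^{-1/5})$.
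\end{theorem}

\begin{theorem}\label{thm:bullet}
There is an absolute constant $\varepsilon>0$ with the following property. Write $G(\eta)=\mu([-\eta,\eta])$, and suppose that $\mu$ has a density $f$ satisfying
\begin{equation}\label{eq:hyp}
|v|f(v)\le\frac{\varepsilon\,G(|v|)}{1+\log(1/|v|)}\qquad\text{for all }0<|v|\le1.
\end{equation}
Then $\theta(c)>0$ if and only if $c<0$. Moreover, almost surely infinitely many particles survive on the half-line, and their velocities increase to $0$.
\end{theorem}

Condition \eqref{eq:hyp} holds for $G(\eta)=(1+\log(1/\eta))^{-a}$ with $0<a\le2\varepsilon$. Thus, if bullets have speeds $1/(2+v_i)$, which then have a positive density on $[1/3,1]$, the first bullet can survive exactly when its speed exceeds $1/2$. We know of no earlier continuous law for which a nontrivial critical speed has been established, and of no earlier polynomial bound on $\rho(t)$ for a continuous law. The laws in Theorem \ref{thm:bullet} are strongly concentrated near one velocity, however, and we do not settle the conjecture for uniform speeds. Formula \eqref{eq:theta} reduces that conjecture to the convergence of a series.

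The rest of the paper has three parts. Section \ref{sec:proof} contains the proofs of Theorems \ref{thm:cycles} and \ref{thm:SA}. In Section \ref{sec:examples} we work out small cases and derive universal bounds on $\theta_n(0)$. Section \ref{sec:application} uses these bounds to prove Theorems \ref{thm:density} and \ref{thm:bullet}.

\section{Proof of main results}\label{sec:proof}

A \textit{letter} is a pair $(d,v)\in(0,\infty)\times\R$. A \textit{word} $w=a_1\cdots a_n$, with $a_i=(d_i,v_i)$, stands for the system of $n$ particles started at $x_i=d_1+\dots+d_i$. Particle $i$ has the \textit{line} $t\mapsto x_i+v_it$ and a lifetime $T_i\in(0,\infty]$. Its \textit{trajectory} is the part of its line with $0\le t\le T_i$.

Call a finite set of letters \textit{generic} if its velocities are linearly independent over the field generated by its gaps. This field is countable and $\mu$ has no atoms, so i.i.d.\ letters are almost surely generic. In this section all words consist of distinct letters from a generic set. Three lines through a point would give a linear relation among the velocities. Hence no three lines are concurrent, either in a word or in its periodic extension.

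We use two facts that follow by going through the collisions in time order. First, split the particles into two groups, and suppose that the trajectories of the groups are disjoint, either in the joint system or when each group is run alone. Then each group evolves in the joint system as it does alone. Second, as long as a particle is alive, the particles on either side of it evolve as they would alone.

For $0\le k<n$ define
\begin{equation}\label{eq:tau}
\tau_k(w)=\min_{k<i\le n}\Big(v_i+\frac{x_i-x_k}{T_i}\Big),
\end{equation}
and put $\tau_n(w)=\infty$. Thus $\tau_k$ is the largest $c$ such that the trajectories of particles $k+1,\dots,n$ stay weakly to the right of the ray $x_k+ct$. The $i$th term in \eqref{eq:tau} equals $v_i$ if particle $i$ survives. If it collides with particle $j$, the term is the velocity of the ray from $x_k$ through the collision point, namely
\begin{equation}\label{eq:form}
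\frac{(x_j-x_k)v_i-(x_i-x_k)v_j}{x_j-x_i}.
\end{equation}

We call a nonempty word a \textit{block} if $\tau_m\le\tau_0$ for all $0<m<n$, and we call $\tau_0$ its \textit{slope}. By \eqref{eq:form}, the slope is a nonzero linear form in the velocities of the block. So blocks on disjoint sets of letters have different slopes.

The following lemma says that a word can be cut at the first strict record of the sequence $(\tau_k)$.

\begin{lemma}\label{lem:key}
Let $c=\tau_0(w)$, and let $k\ge1$ be the first index with $\tau_k(w)>c$. Then the trajectories of particles $1,\dots,k$ lie in the strip $\{ct\le x\le x_k+ct\}$, and all other trajectories lie strictly to its right.
\end{lemma}

\begin{proof}
Subtracting $c$ from all velocities, we may assume $c=0$. By the definitions of $\tau_0$ and $\tau_k$, we only need to show that no particle $m\le k$ gets strictly to the right of $x_k$.

Let $0\le m<k$. Then $\tau_m\le0<\tau_k$. For $i>k$, the $i$th term in the definition of $\tau_m$ is at least $\tau_k$, so the minimum is attained at some index $m'\in(m,k]$. Particle $m'$ has $v_{m'}\le0$, and it either reaches $x_m$ or lives forever.

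Taking $m=k-1$ gives $v_k\le0$, which settles particle $k$. Suppose that a particle $m$ with $1\le m<k$ gets strictly to the right of $x_k$. Then $v_m>0$, and its line meets the line of $m'$ at a point with abscissa in $(x_m,x_{m'}]$. Both particles reach this point. So particle $m$ is annihilated there, which is a contradiction.
\end{proof}

\begin{lemma}\label{lem:factor}
Every word is, in exactly one way, a concatenation of blocks with strictly increasing slopes. In such a concatenation each block evolves as it does alone, and $\tau_0$ is the slope of the first block. A block of even length has no survivor. In a block of odd length, the only survivor is the last particle, and its velocity is the slope.
\end{lemma}

\begin{proof}
Take $c$ and $k$ as in Lemma \ref{lem:key}, and write $w=pq$ where $p$ has $k$ letters. By that lemma, $p$ and $q$ do not interact. For $m<k$, the minimum defining $\tau_m(w)$ is attained within $p$, so $\tau_m(p)=\tau_m(w)$. Hence $p$ is a block of slope $c$, while $\tau_0(q)=\tau_k(w)>c$. Existence follows by induction.

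Conversely, let $w=b_1\cdots b_r$, where the $b_i$ are blocks with slopes $c_1<\dots<c_r$. By Lemma \ref{lem:key}, each block run alone stays in its own strip. These strips are disjoint for $t>0$, so the blocks do not interact. If $b_1$ has $k$ letters, it follows that
\[
\tau_0(w)=c_1,\qquad \tau_m(w)\le c_1\quad(0<m<k),\qquad \tau_k(w)>c_1.
\]
So $b_1$ is the prefix $p$ found above, and uniqueness follows by induction.

Finally, a survivor of a block of slope $c$ stays in the strip forever, so it has velocity $c$. The velocities are distinct, so there is at most one survivor. Particles disappear in pairs, so there is one exactly when the length is odd. Suppose that this survivor has index $s$ and is not the last particle. The particles to its right all die strictly to the right of its line. This gives $\tau_s>c$, contrary to the definition of a block.
\end{proof}

The rotation speed \eqref{eq:Gamma} is defined for any word, and it is unchanged by cyclic rotation of the letters. The next statement is our cycle lemma.

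\begin{lemma}\label{lem:cycle}
Exactly one cyclic rotation of a nonempty word is a block, and its slope is the rotation speed of the word. If the length is odd, this is the velocity of the only survivor on the circle.
\end{lemma}

\begin{proof}
For a set $A$ of letters, let $\beta(A)$ be the number of orderings of $A$ that are blocks. Blocks on disjoint sets have different slopes, so any family of them can be sorted by slope in exactly one way. Lemma \ref{lem:factor} therefore gives
\[
|A|!=\sum_{\mathcal P}\ \prod_{B\in\mathcal P}\beta(B),
\]
where $\mathcal P$ runs over the set partitions of $A$. The numbers $(|B|-1)!$ satisfy the same identity, as one sees by decomposing permutations into cycles. By induction, $\beta(A)=(|A|-1)!$. This is also the number of rotation classes, so it suffices to show that each class contains at most one block.

Let $b$ be a block of length $n$ and slope $c$, and repeat it periodically. Run separately, the copies of $b$ stay in adjacent strips. A particle can touch the left boundary of its strip only at its own collision point, and no third line passes through that point. Hence the copies do not interact.

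Let $\sigma_k$ be the infimum in \eqref{eq:Gamma}. Then $\sigma_0=c$, and $\sigma_k\le\tau_k(b)\le c$ for $0<k<n$. So the rotation speed is $c$.

If $n$ is odd, the circle has a single survivor. It has velocity $c$ and is the last letter of $b$, which identifies the rotation. If $n$ is even, both $\tau_k(b)$ and $c$ are of the form \eqref{eq:form}. By genericity, they could be equal only if they came from the same collision. But the rays from $0$ and from $x_k>0$ through a given point have different velocities. Hence $\sigma_k<c$ for $0<k<n$. Thus $b$ begins right after the unique maximizer of $\sigma_k$, which again identifies the rotation.
\end{proof}

\noindent\textbf{Proof of Theorem \ref{thm:cycles}.} The pathwise assertions are Lemma \ref{lem:factor}. For the law, fix a generic set of $n$ labelled letters. Given an ordering of them, read each of its blocks as a cycle. By Lemmas \ref{lem:factor} and \ref{lem:cycle}, this is a bijection from orderings to permutations of the labels. Its inverse rotates each cycle into a block and sorts the blocks by slope.

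Now take i.i.d.\ letters and arrange them in an independent uniform order. The resulting word is i.i.d. Given the letters, the associated permutation is uniform, so it is independent of the letters. Hence, given the permutation, its cycles carry independent words of i.i.d.\ letters. The slopes are the rotation speeds of these words. $\blacksquare$

\medskip
To pass to the infinite system, we need to compare it with its truncations. The next fact is due to Meisel \cite{meisel}; we include a proof for completeness.

\begin{lemma}\label{lem:trunc}
Suppose that the support of $\mu$ is bounded below. Almost surely, if the test particle survives in the infinite system, then it survives against the first $n$ particles for all large $n$. Consequently $\theta_n(c)\to\theta(c)$.
\end{lemma}

\begin{proof}
Up to any fixed time, the fate of the test particle is the same in the infinite system and in all large truncations. So death in the infinite system implies death in all large truncations, and it suffices to prove the first assertion when $\theta(c)>0$.

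Let $A_m$ be the event that particle $m$ kills the test particle in the system truncated at $m$. It depends only on $a_1,\dots,a_m$, and it implies $v_m<c$. Suppose that $A_m$ occurs and that the particles to the right of $m$, run alone, never meet its line. Then the test particle dies in the infinite system. Hence
\[
\PP(\text{death}\mid a_1,\dots,a_m)\ge\theta(v_m)\ge\theta(c)\qquad\text{on }A_m.
\]
By L\'evy's zero-one law, on the event of survival only finitely many $A_m$ occur, almost surely.

If particle $m$ kills the test particle in some truncation, then $A_m$ occurs. So on the event of survival there are finitely many possible killers, and each has a fixed possible time of collision. Up to the latest of these times, the test particle is alive in all large truncations, so it survives in them.
\end{proof}

\noindent\textbf{Proof of Theorem \ref{thm:SA}.} Let $w$ be the word of the first $n$ letters. The test particle survives if $c<\tau_0(w)$ and is hit if $c>\tau_0(w)$. Equality has probability zero by \eqref{eq:form}. By Lemma \ref{lem:factor}, $\theta_n(c)$ is therefore the probability that all slopes exceed $c$. For numbers $p_\ell\in[0,1]$, the cycle lengths of a uniform permutation of $n$ elements satisfy the exponential formula
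\begin{equation}\label{eq:exp}
\sum_{n\ge0}u^n\,\EE\prod_ip_{\ell_i}=\exp\Big(\sum_{\ell\ge1}p_\ell\frac{u^\ell}{\ell}\Big).
\end{equation}
Taking $p_\ell=\PP(\Gamma_\ell>c)$ and using Theorem \ref{thm:cycles} gives \eqref{eq:main}. Multiplying by $1-u$, letting $u\uparrow1$ and applying Lemma \ref{lem:trunc} gives \eqref{eq:theta}.

For the last assertion, fix $c<c_*$. For $n\ge0$, let $L_n$ be the event that all blocks of $a_1\cdots a_n$ have slope at most $c$. Let $E_n$ be the event that $L_n$ occurs and that a test particle of velocity $c$, placed at $x_n$, survives against $a_{n+1},a_{n+2},\dots$. The two conditions are independent.

On $E_n$, Lemmas \ref{lem:trunc} and \ref{lem:factor} show that for all large $N$, the blocks of $a_1\cdots a_N$ with slope at most $c$ have total length $n$. So the events $E_n$ are almost surely disjoint. By Theorem \ref{thm:cycles}, \eqref{eq:exp} and \eqref{eq:theta},
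\[
\sum_{n\ge0}\PP(E_n)=\theta(c)\sum_{n\ge0}\PP(L_n)=\theta(c)\exp\Big(\sum_{\ell\ge1}\frac{\PP(\Gamma_\ell\le c)}{\ell}\Big)=1.
\]

On $E_n$, the ray $x_n+ct$ separates the first $n$ particles from the others, and none of the others can survive with velocity below $c$. So the survivors of velocity at most $c$ are almost surely those of the word $a_1\cdots a_n$. Let $g:\R\to[0,1]$ be measurable. Repeat the last computation with a factor $g(\text{slope})$ for each odd block. This gives
\[
\EE\prod_{\text{survivors }i:\ v_i\le c}g(v_i)=\exp\Big(-\sum_{\ell\text{ odd}}\frac1\ell\,\EE\big[1-g(\Gamma_\ell);\ \Gamma_\ell\le c\big]\Big),
\]
which is the generating functional of the asserted Poisson process on $(-\infty,c]$. Lastly, given $v_i$, particle $i$ survives with probability at most $\theta(v_i)$. So almost surely no survivor has velocity $c_*$ or more. $\blacksquare$

\section{Computation and examples}\label{sec:examples}

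We begin with the smallest cases, where the formulas can be checked by hand.

\begin{example}[Two and three particles]
Clearly $\Gamma_1=v_1$. A word of two letters is a block exactly when $v_1>v_2$, and for unit gaps its slope is $2v_1-v_2$. If $\mu$ is uniform on $[-1,1]$, this gives $\PP(\Gamma_2>0)=7/8$. Then \eqref{eq:main} yields
\[
\theta_1(0)=\tfrac12,\qquad\theta_2(0)=\tfrac18+\tfrac7{16}=\tfrac9{16}.
\]
The two terms correspond to $0<v_1<v_2$ and to a collision to the right of the origin. Note that $\theta_n(c)$ need not be monotone in $n$.

Next take three letters $a,b,e$, listed in order of increasing velocity. The word $eab$ is always a block. Let $s$ be the slope of the block $ba$. If $s$ exceeds the velocity of $e$, then $bae$ is a block and $eba$ splits as $e\,|\,ba$. Otherwise $eba$ is a block and $bae$ splits as $ba\,|\,e$. The geometry decides which words are blocks, but there are always two. $\blacktriangle$
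\end{example}

\begin{example}[The number of survivors]
Let $N_n$ be the number of survivors among $n$ particles. By Theorem \ref{thm:cycles} and \eqref{eq:exp},
\[
\sum_{n\ge0}u^n\,\EE\big(y^{N_n}\big)=\frac1{\sqrt{1-u^2}}\Big(\frac{1+u}{1-u}\Big)^{y/2}.
\]
In particular $\PP(N_{2m}=0)=\binom{2m}{m}4^{-m}$. This is the law found in \cite{BM}. Our proof shows that it holds for every fixed generic set of letters arranged in uniform random order. $\blacktriangle$
\end{example}

For symmetric walks with continuous steps, \eqref{eq:SA} gives a persistence probability that does not depend on the step law. Here the odd terms of \eqref{eq:main} are universal in the same way, and this is enough for two-sided bounds.

\begin{prop}\label{prop:universal}
If $\mu$ is symmetric, then $\PP(\Gamma_n>0)=1/2$ for odd $n$, and $\PP(\Gamma_n>0)\ge1/2$ for even $n$. Consequently, for an absolute constant $C$ and all $n\ge0$,
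\[
\binom{2n}{n}4^{-n}\le\theta_n(0)\le C(n+1)^{-1/4}.
\]
\end{prop}

\begin{proof}
The law of the system on the circle is invariant under reflection, up to rotation. For odd $n$, $\Gamma_n$ is the velocity of the survivor, so it is symmetric and almost surely nonzero.

For even $n$, consider the last collision on the circle. Let particle $i$ be its left participant, and let $v'<v_i$ be the velocity of the right one. No trajectory crosses the line of $i$ before time $T_i$, and no particle is alive afterwards. Taking the ray from $x_{i-1}$ in \eqref{eq:Gamma} thus gives $\Gamma_n>v_i$. By reflection, the events $\{v_i>0\}$ and $\{v'<0\}$ have the same probability, and at least one of them occurs. Hence $\PP(\Gamma_n>0)\ge1/2$.

The coefficients of the right side of \eqref{eq:main} are increasing in each $\PP(\Gamma_n>0)$. So $\theta_n(0)$ lies between the coefficients of $u^n$ in
\[
(1-u)^{-1/2}\qquad\text{and}\qquad(1-u)^{-1/2}(1-u^2)^{-1/4}.
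\]
The former is $\binom{2n}{n}4^{-n}$. The latter is at most a constant times
\[
\sum_{0\le j\le n/2}(j+1)^{-3/4}(n-2j+1)^{-1/2}=O\big((n+1)^{-1/4}\big).\qedhere
\]
\end{proof}

\section{Application: Clustering and the bullet problem}\label{sec:application}

In this section the gaps equal $1$, and $\mu$ is symmetric, atomless and supported in $[-1,1]$. The letter $C$ denotes absolute constants, which may change from line to line. A particle is \textit{alive} at time $t$ if its lifetime exceeds $t$.

\subsection{Decay of the density}

We compare the system on $\Z$ with independent finite systems. The comparison rests on the standard observation that a local change in an annihilating system does not multiply.

\begin{lemma}\label{lem:disc}
Consider two systems built on the same finite family of lines, no three of them concurrent. In either system, some particles may be absent from the start or may be deleted later. Let $D$ be the number of particles alive in exactly one of the systems. Then collisions never increase $D$, and each deletion increases it by at most one.
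\end{lemma}

\begin{proof}
The claim about deletions is clear. A crossing of two lines can change $D$ only if it is a collision in exactly one system. Then $k\le1$ of the two particles are alive in the other system, and their contribution to $D$ changes from $2-k$ to $k$.
\end{proof}

Run the particles $1,\dots,n$ alone, and call $(\frac12,n+\frac12)$ their \textit{cell}. For a Borel set $I$, let $N_n(I,t)$ be the number of these particles that have velocity in $I$ and, at time $t$, are alive and inside the cell.

\begin{lemma}\label{lem:cell}
For all $n\ge1$, $t>0$ and $I$, the system on $\Z$ satisfies
\[
\Big|\,\PP(\text{particle $0$ is alive at time $t$},\ v_0\in I)-\frac1n\,\EE N_n(I,t)\Big|\le Cn^{-1/4}.
\]
\end{lemma}

\begin{proof}
We first bound the expected number $e_n$ of particles that ever leave the cell. Suppose that particle $i$ leaves it on the left, at time $s$. Until time $s$, the particles $1,\dots,i-1$ evolve as they would alone, and they stay to the left of particle $i$. Those that are alive at time $s$ have left the cell, so they have negative velocity. Hence, when run alone, these $i-1$ particles never reach the point $i$. By reflection, this has probability $\theta_{i-1}(0)$. Exits on the right are symmetric, so Proposition \ref{prop:universal} gives
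\[
e_n\le2\sum_{i=0}^{n-1}\theta_i(0)\le Cn^{3/4}.
\]

Now divide the particles $1,\dots,mn$ into $m$ consecutive cells. Compare their evolution with the one in which each particle is deleted when it leaves its cell. In the second system the cells do not interact. Inside each cell, the evolution is that of $n$ particles run alone, because a particle that has left can only meet others that have left. By Lemma \ref{lem:disc}, at any time the two systems differ in at most $me_n$ particles on average.

Up to time $t$, the first system agrees with the system on $\Z$, except for particles that start within distance $2t$ of its ends. Divide by $mn$ and let $m\to\infty$.
\end{proof}

\noindent\textbf{Proof of Theorem \ref{thm:density}.} Apply Lemma \ref{lem:cell} with $n=\lfloor\ell\rfloor$ and $I=\{v:|v|t\ge\ell\}$. A particle that has moved a distance $\ell$ is outside its cell, so $N_n(I,t)=0$. This proves \eqref{eq:travel}. It follows that
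\[
\rho(t)\le\mu([-\ell/t,\ell/t])+C\ell^{-1/4},
\]
and for a bounded density we take $\ell=t^{4/5}$. $\blacksquare$

\subsection{Survival in the bullet problem}

The proof of Theorem \ref{thm:bullet} has two steps. We first show that slow decay of the density forces $c_*=0$. We then prove that the decay is slow under \eqref{eq:hyp}.

\begin{prop}\label{prop:criterion}
If $\rho(t)\ge t^{-1/5}$ for all large $t$, then $\theta(c)>0$ for every $c<0$.
\end{prop}

\begin{proof}
Fix $c<0$, and put $I=[c/2,-c/2]$ and $t=2n/|c|$. Run $n$ particles alone, and let $N$ be the number of them that have velocity in $I$ and are alive at time $t$.

By \eqref{eq:travel}, the particles on $\Z$ that are alive at time $t$ with velocity outside $I$ have density at most $Cn^{-1/4}$. So Lemma \ref{lem:cell} gives, for large $n$,
\[
\EE N\ge n\rho(t)-Cn^{3/4}\ge\delta n^{4/5},
\]
where $\delta>0$ depends on $c$. Resampling one velocity replaces one line by another. By Lemma \ref{lem:disc}, this almost surely changes $N$ by at most $2$. The Azuma--Hoeffding inequality then yields
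\[
\PP(N=0)\le\exp(-\delta^2n^{3/5}/8).
\]

Suppose that the word of these $n$ particles is a block of slope at most $c$. By Lemma \ref{lem:key}, all its trajectories lie weakly to the left of the ray $n+cs$, $s\ge0$. Every particle with velocity in $I$ must then die before time $2n/|c|$, so $N=0$. By Lemma \ref{lem:cycle} and the invariance of the law under rotation,
\[
\PP(\Gamma_n\le c)=n\,\PP(\text{the word is a block of slope at most }c)\le n\,\PP(N=0).
\]
Hence the series in \eqref{eq:theta} converges.
\end{proof}

From now on we assume \eqref{eq:hyp} with some $\varepsilon\le1/2$. Since $G'=2f$, integrating \eqref{eq:hyp} gives
\begin{equation}\label{eq:G}
\frac{G(\eta)}{G(\eta')}\le\Big(\frac{1+\log(1/\eta')}{1+\log(1/\eta)}\Big)^{2\varepsilon}\qquad(0<\eta'<\eta\le1).
\end{equation}
In particular $G(\eta)\ge(1+\log(1/\eta))^{-2\varepsilon}$. Also $f(v)\le1/|v|$.

Let $s(v,t)$ be the probability that a particle of velocity $v$, placed at the origin of the system on $\Z$, is alive at time $t$. The next lemma says that very slow particles behave like static ones.

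\begin{lemma}\label{lem:slow}
If $t\ge2$ and $|v|\le t^{-4}$, then $|s(v,t)-s(0,t)|\le C/t$.
\end{lemma}

\begin{proof}
Run the particles on the positive sites alone, and do the same for the negative sites. The particle at the origin is alive at time $t$ exactly when no trajectory of these two systems has met its line by then. For both velocities $v$ and $0$, this line stays in $J=[-\kappa,\kappa]$ up to time $t$, where $\kappa=t^{-3}$.

Suppose that by time $t$ some trajectory meets one of the two lines but not the other. Then it enters $J$ without passing through it. So the corresponding particle is in $J$ at time $t$, or it is annihilated in $J$ by that time. By symmetry, consider the positive side. Only particles starting in $[1,t+1]$ can reach $J$ by time $t$.

If particle $i$ is in $J$ at time $t$, then $v_i<0$ and $\log|v_i|$ lies in a fixed interval of length
\[
\log\frac{i+\kappa}{i-\kappa}\le3\kappa.
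\]
Since $f(v)\le1/|v|$, this has probability at most $3\kappa$. If the lines of $i$ and $j$ meet at a point $y\in J$, then $v_j/v_i=(j-y)/(i-y)$. Given $v_i$, this confines $\log|v_j|$ to an interval of length at most $6\kappa$, and it fixes the sign of $v_j$. So it has probability at most $6\kappa$. A union bound over $i$ and $j$ gives $Ct^2\kappa=C/t$.
\end{proof}

\begin{prop}\label{prop:lower}
If $\varepsilon$ is a sufficiently small absolute constant, then $\rho(t)\ge(C\log t)^{-2}$ for all large $t$.
\end{prop}

\begin{proof}
Let $t_0\ge2$ be a constant to be chosen, and define
\[
t_{j+1}=t_j^2,\qquad\eta_j=t_j^{-4},\qquad G_j=G(\eta_j),\qquad r_j=s(0,t_j).
\]
Fix $j\ge3$, and call a particle \textit{slow} if its speed is at most $\eta_{j+1}$. Two slow particles cannot meet by time $t_{j+1}$. So a slow particle that dies during $(t_j,t_{j+1}]$ is killed by a particle that is not slow and was alive at time $t_j$. Each particle kills at most one other. By translation invariance,
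\begin{equation}\label{eq:count}
\PP(\text{slow, alive at }t_{j+1})\ge\PP(\text{slow, alive at }t_j)-\PP(\text{not slow, alive at }t_j),
\end{equation}
where all events refer to particle $0$.

By Lemma \ref{lem:slow}, the left side is at most $(r_{j+1}+C/t_{j+1})G_{j+1}$, and the first term on the right is at least $(r_j-C/t_j)G_{j+1}$. We split the last term at the speed $\eta_{j-3}=t_j^{-1/2}$.

A particle of speed above $\eta_{j-3}$ that is alive at time $t_j$ has moved at least $t_j^{1/2}$. By \eqref{eq:travel}, these particles contribute at most $Ct_j^{-1/8}$. A particle of speed in $(\eta_{j+1},\eta_{j-3}]$ that is alive at time $t_j$ was also alive at time $t_{j-3}=t_j^{1/8}$. By Lemma \ref{lem:slow}, these particles contribute at most
\[
(r_{j-3}+Ct_j^{-1/8})(G_{j-3}-G_{j+1}).
\]

By \eqref{eq:G}, we have $G_{j-3}\le16^{2\varepsilon}G_{j+1}$ and $1/G_{j+1}\le1+8\log t_j$. Dividing \eqref{eq:count} by $G_{j+1}$, we obtain
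\begin{equation}\label{eq:rec}
r_{j+1}\ge r_j-(16^{2\varepsilon}-1)\,r_{j-3}-C_1t_j^{-1/8}\log t_j\qquad(j\ge3).
\end{equation}
Here $C_1$ does not depend on $\mu$, $\varepsilon$ or $t_0$.

Choose $t_0$ so large that $C_1t_j^{-1/8}\log t_j\le2^{-j}$ for all $j\ge3$. A static particle at the origin is alive at time $t_3$ if all other particles within distance $t_3$ have speed less than $1/t_3$. Hence
\[
r_3\ge G(1/t_3)^{2t_3}\ge(1+\log t_3)^{-4\varepsilon t_3}.
\]
Now choose $\varepsilon$ so small that the right side is at least $1/2$ and $16^{2\varepsilon}-1\le1/32$.

We claim that $r_{j+1}\ge r_j/2$ for all $j\ge0$. For $j\le2$ this holds because $1/2\le r_3\le r_2\le r_1\le r_0\le1$. Let $j\ge3$, and assume the claim for smaller indices. Then $r_{j-3}\le8r_j$ and $r_j\ge2^{2-j}$. So each of the two subtracted terms in \eqref{eq:rec} is at most $r_j/4$, and the claim follows.

Thus $r_j\ge2^{2-j}$ for all $j\ge3$, where $2^j=\log t_j/\log t_0$. By Lemma \ref{lem:slow} and \eqref{eq:G}, for large $j$,
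\[
\rho(t_j)\ge(r_j-C/t_j)\,G_j\ge(C\log t_j)^{-2}.
\]
The function $\rho$ is non-increasing and $\log t_{j+1}=2\log t_j$, so the assertion follows for all large $t$.
\end{proof}

\noindent\textbf{Proof of Theorem \ref{thm:bullet}.} Propositions \ref{prop:lower} and \ref{prop:criterion} show that $\theta(c)>0$ for all $c<0$. Proposition \ref{prop:universal} and Lemma \ref{lem:trunc} give $\theta(0)=0$, and hence $\theta(c)=0$ for all $c\ge0$. So $c_*=0$.

By Theorem \ref{thm:SA}, the surviving velocities form a Poisson process on $(-\infty,0)$. Its intensity is finite on $(-\infty,c]$ for each $c<0$, because $\theta(c)>0$. By Proposition \ref{prop:universal}, its total intensity is $\sum_{n\text{ odd}}1/(2n)=\infty$. So there are infinitely many survivors, and their velocities accumulate only at $0$. Survivors never meet, so their velocities increase from left to right. $\blacksquare$

\begin{remark}
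We do not expect the exponent in Theorem \ref{thm:density} to be sharp. For the uniform law on $[-1,1]$, simulations suggest that $\rho(t)$ decays with an exponent near $3/4$ \cite{BRL}. For bullets with uniform speeds on $(0,1)$, Theorem \ref{thm:SA} shows that the survival conjecture is equivalent to the convergence of $\sum_nn^{-1}\PP(\Gamma_n\le c)$ for some $c>1$, where the velocities are the reciprocals of the speeds. This remains open.
\end{remark}

\begin{thebibliography}{99}

\bibitem{APRU} J. Abramson, J. Pitman, N. Ross and G. Uribe Bravo. Convex minorants of random walks and L\'evy processes. \emph{Electron. Commun. Probab.} 16 (2011), 423--434.

\bibitem{andersen} E. Sparre Andersen. On the fluctuations of sums of random variables II. \emph{Math. Scand.} 2 (1954), 195--223.

\bibitem{BRL} E. Ben-Naim, S. Redner and F. Leyvraz. Decay kinetics of ballistic annihilation. \emph{Phys. Rev. Lett.} 70 (1993), 1890--1893.

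\bibitem{BM} N. Broutin and J.-F. Marckert. The combinatorics of the colliding bullets. \emph{Random Structures Algorithms} 56 (2020), 401--431.

\bibitem{durrett} R. Durrett and J. E. Steif. Some rigorous results for the Greenberg--Hastings model. \emph{J. Theoret. Probab.} 4 (1991), 669--690.

\bibitem{dygert} B. Dygert, C. Kinzel, M. Junge, A. Raymond, E. Slivken and J. Zhu. The bullet problem with discrete speeds. \emph{Electron. Commun. Probab.} 24 (2019).

\bibitem{elskens} Y. Elskens and H. L. Frisch. Annihilation kinetics in the one-dimensional ideal gas. \emph{Phys. Rev. A} 31 (1985), 3812--3816.

\bibitem{fisch} R. Fisch. Clustering in the one-dimensional three-color cyclic cellular automaton. \emph{Ann. Probab.} 20 (1992), 1528--1548.

\bibitem{HST} J. Haslegrave, V. Sidoravicius and L. Tournier. Three-speed ballistic annihilation: phase transition and universality. \emph{Selecta Math. (N.S.)} 27 (2021).

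\bibitem{lyu} H. Lyu and D. Sivakoff. Persistence of sums of correlated increments and clustering in cellular automata. arXiv:1706.08117 (2017).

\bibitem{meisel} J. Meisel. The critical velocity of the bullet process appears pathwise. Preprint (2025).

\bibitem{piasecki} J. Piasecki. Ballistic annihilation in a one-dimensional fluid. \emph{Phys. Rev. E} 51 (1995), 5535--5540.

\bibitem{ST} V. Sidoravicius and L. Tournier. Note on a one-dimensional system of annihilating particles. \emph{Electron. Commun. Probab.} 22 (2017).

\bibitem{spitzer} F. Spitzer. A combinatorial lemma and its application to probability theory. \emph{Trans. Amer. Math. Soc.} 82 (1956), 323--339.

\end{thebibliography}

\end{document}
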